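\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sfg}{\mathsf g}
\newcommand{\bhm}{\mathfrak m}
\newcommand{\bha}{\mathbf a}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ric}{\mathrm{Ric}}
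\newcommand{\Riem}{\mathrm{Riem}}
\newcommand{\app}{\mathrm{app}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pfstep}[1]{\smallskip$\bullet$\ \textit{#1}}

\begin{document}

\title[Sharp linear stability of Kerr]{Sharp decay in the linear stability of subextremal Kerr black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the decay rate of linearized perturbations of a subextremal Kerr black hole in spatially compact regions. If the initial data are of size $O(r^{-\beta})$, $\beta>-2$, then the solution converges, modulo a pure gauge term, to a linearized Kerr metric at the rate $t^{-\min(\beta+2,7)}$. No choice of gauge improves this rate, and convergence can fail for $\beta=-2$. For the data considered by H\"afner, Hintz and Vasy, $1<\beta<2$, this gains two powers of $t$ and removes an $\eps$-loss. The main step is an estimate at fixed time, local in space, which bounds a metric perturbation modulo gauge and the Kerr family by its Teukolsky scalars. We combine it with an extension of Millet's decay theorem for the Teukolsky equation to data with arbitrary polynomial decay.
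\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{SI}

The Kerr family is linearly stable as a solution of the Einstein vacuum equation. H\"afner--Hintz--Vasy proved this first for slow rotation \cite{HHV21} and then in the full subextremal range \cite{HHV25}. In both papers, data of size $O(r^{-1-\alpha})$, $0<\alpha<1$, are shown to produce solutions which settle down at the rate $t^{-1-\alpha+\eps}$. Here we find how much decay of the data is really needed, and the exact rate of convergence.

Let $g=g_b$ be the Kerr metric with parameters $b=(\bhm,\bha)\in\R\times\R^3$, where $a:=|\bha|<\bhm$. Put $r_\pm=\bhm\pm\sqrt{\bhm^2-a^2}$ and fix $r_0\in(r_-,r_+)$. We work on
\[
  M=[0,\infty)_t\times X,\qquad X=[r_0,\infty)_r\times\Sph^2_\omega.
\]
The level sets of $t$ are spacelike and cross the future event horizon, and $t$ is the Boyer--Lindquist time for large $r$. We study smooth real solutions of the linearized Einstein vacuum equation
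\begin{equation}
\label{EqEin}
  D_g\Ric(h)=0.
\end{equation}
Among them are the pure gauge tensors $\cL_Vg$ and the linearized Kerr metrics $\dot g_b(\dot b)=\frac{d}{ds}g_{b+s\dot b}|_{s=0}$.

The initial data $(\dot\gamma,\dot k)$ of $h$ are the linearized first and second fundamental forms of $\Sigma_0=t^{-1}(0)$. Every smooth solution of the linearized constraint equations arises in this way. For pairs $f=(f_0,f_1)$ on $X$ we set
\begin{equation}
\label{EqDataNorm}
  \|f\|_{\beta,N}=\sum_{i+j\leq N}\sup_X\,r^\beta\Bigl(|(r\pa_r)^i\slashed\nabla^jf_0|+r\,|(r\pa_r)^i\slashed\nabla^jf_1|\Bigr).
\end{equation}
Here $\slashed\nabla$ is the covariant derivative on $\Sph^2$, and tensors are represented by their components in the Cartesian coordinates $r\omega$. For $u$ defined on $M$ and $R_0\geq4\bhm$, we write $\|u\|_{k,R_0,\tau}$ for the supremum over $\{t=\tau,\ r\leq R_0\}$ of all spacetime derivatives of $u$ of order at most $k$.

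\begin{thm}
\label{ThmMain}
Let $|\bha|<\bhm$, and let $h$ solve \eqref{EqEin} on $M$ with initial data $(\dot\gamma,\dot k)$. There are $\dot b\in\R^4$ and a smooth vector field $V$ on $M$ such that the remainder in
\begin{equation}
\label{EqDecomp}
  h=\dot g_b(\dot b)+\cL_Vg+\tilde h
\end{equation}
has the following property. For all $\beta\geq-2$, $k\in\N_0$ and $R_0\geq4\bhm$ there are $N$ and $C$, independent of $h$, such that
\begin{equation}
\label{EqMain}
  \|\tilde h\|_{k,R_0,t}\leq C\la t\ra^{-\min(\beta+2,\,7)}\,\|(\dot\gamma,\dot k)\|_{\beta,N},\qquad t\geq0.
\end{equation}
\end{thm}

\begin{thm}
\label{ThmSharp}
For every $\beta\geq-2$ there are $R_0$ and a solution $h$ of \eqref{EqEin}, with $\|(\dot\gamma,\dot k)\|_{\beta,N}<\infty$ for all $N$, such that every decomposition \eqref{EqDecomp} of $h$ satisfies
\[
  \limsup_{t\to\infty}\,t^{\min(\beta+2,\,7)}\|\tilde h\|_{0,R_0,t}>0.
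\]
\end{thm}

Thus linear stability holds precisely for $\beta>-2$, a range which includes growing data. For $\beta=1+\alpha$, the rate $t^{-1-\alpha+\eps}$ of \cite[Theorem~1.1]{HHV21} and \cite[Theorem~1.1]{HHV25} becomes $t^{-3-\alpha}$. For $\beta\geq5$, the whole metric perturbation obeys Price's law $t^{-7}$.

The fastest rate for the metric that we know of in earlier work is $t^{-3}$. It was obtained by Hintz \cite[Corollary~11.67]{Hin26} in his proof of the nonlinear stability of subextremal Kerr. The data in that paper are finite sums of terms $r^{-z}(\log r)^j$, $z>1$, plus an $O(r^{-3-\eps})$ remainder. They satisfy our hypothesis with some $\beta>1$, so \eqref{EqMain} gives a strictly faster local rate for all of them, and it requires no expansion.

In three respects \cite{HHV21,HHV25} give more than we do. They use a wave map gauge and describe $V$, they have estimates up to null infinity, and they need only eight derivatives of the data. We do not estimate $V$, and we do not keep track of $N$.

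\subsection{Ingredients of the proof}

Let $\psi_{\pm2}[h]$ be the Teukolsky scalars of $h$, that is, the two extreme components of the linearized Weyl tensor, normalized as in \eqref{EqScalars}. The first ingredient is that they control $h$ with no loss of decay.

\begin{thm}
\label{ThmRec}
Every solution $h$ of \eqref{EqEin} on $M$ has a decomposition \eqref{EqDecomp}, linear in $h$, with the following property. For all $k\in\N_0$ and $R_0\geq4\bhm$ there are $k'$ and $C$, independent of $h$, such that
\[
  \|\tilde h\|_{k,R_0,\tau}\leq C\sum_{s=\pm2}\|\psi_s[h]\|_{k',R_0,\tau}\qquad\text{for all }\tau\geq0.
\]
\end{thm}

Nothing is assumed here about $h$ at infinity. To prove the theorem, we attach to every metric $\sfg$ near $g$ a second metric $\eta$, which on Kerr is the flat metric of the Kerr--Schild decomposition. The linearized curvature of $\eta$ is determined by $\psi_{\pm2}[h]$ and by an approximate Killing field $K$. The latter encodes the NUT and acceleration parameters, and we control it by Stokes' theorem. The gauge is then fixed by requiring that $\eta$ be approximately unperturbed.

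The second ingredient is the sharp decay of $\psi_{\pm2}[h]$, whose data are of size $O(r^{-\beta-2})$. We start from Millet's theorems \cite{Mil23}. They treat compactly supported data and, with an $\eps$-loss, one unit interval of decay rates for each spin. We reach all rates by integration in time and a dyadic decomposition of the data. We remove the loss by comparing each dyadic piece with a Minkowskian solution, which obeys the strong Huygens principle.

\subsection{Further related work}

Linear stability was proved for Schwarzschild by Dafermos--Holzegel--Rodnianski \cite{DHR19}. Andersson--B\"ackdahl--Blue--Ma \cite{ABBM} proved it for slowly rotating Kerr, and conditionally in the subextremal range. They recover the metric from the Teukolsky scalars by transport equations, and obtain $t^{-3/2+\eps}$ decay for roughly $O(r^{-7/2})$ data. For the Teukolsky equation, see also Ma--Zhang \cite{MZ23} and Shlapentokh-Rothman--Teixeira da Costa \cite{SRTdC}. For nonlinear stability in the subextremal range, see also Szeftel \cite{Sze26}.

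The case $\psi_{\pm2}[h]=0$ of Theorem~\ref{ThmRec} goes back to Wald \cite{Wal73}, as does the exclusion of the NUT and acceleration parameters by their singularities on the axis. Later treatments of metric reconstruction include Andersson--H\"afner--Whiting \cite{AHW} and Hollands--Toomani \cite{HT24}. Our Lemma~\ref{LemmaWP} is the computation of Walker--Penrose \cite{WP70} with the error terms kept. Its linearization is a form of an identity of Aksteiner--Andersson--B\"ackdahl \cite{AAB19}, and $K$ corresponds to their gauge invariant vector field $\Im\mathcal A$; see \cite{AB18,AABKW} for its role in a complete set of gauge invariants. Characterizations of Kerr by Killing fields and Killing spinors are due to Mars \cite{Mar99} and B\"ackdahl--Valiente Kroon \cite{BVK10}.

Time integrals were introduced into the study of tails by Angelopoulos--Aretakis--Gajic \cite{AAG18}. The matching of a Minkowskian wave to a stationary solution is familiar from Hintz \cite{Hin22} and Luk--Oh \cite{LO24}.

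\subsection{Outline of the paper}

\begin{itemize}
\item In \S\ref{SK} we recall the Kerr family, the Teukolsky equation, and Millet's results.
\item In \S\ref{SR} we prove Theorem~\ref{ThmRec}.
\item In \S\ref{SD}, which is independent of \S\ref{SR}, we prove sharp decay for the Teukolsky equation.
\item In \S\ref{SPf} we prove Theorems~\ref{ThmMain} and~\ref{ThmSharp}.
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Kerr family and the Teukolsky equation}
\label{SK}

\subsection{The Kerr--Schild form}

Take $\bha=(0,0,a)$. In ingoing coordinates $(v,r,\theta,\varphi)$, put $\Delta=r^2-2\bhm r+a^2$, $\zeta=r-ia\cos\theta$, $\varrho=|\zeta|$, and
\begin{gather*}
  n=dv-a\sin^2\theta\,d\varphi,\qquad \ell=\frac{\Delta}{2\varrho^2}\,n-dr,\\
  e^1=\varrho\,d\theta,\qquad e^2=\frac{\sin\theta}{\varrho}\bigl((r^2+a^2)d\varphi-a\,dv\bigr).
\end{gather*}
The Kerr metric and its closed conformal Killing--Yano form are
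\[
  g_b=2\ell n-(e^1)^2-(e^2)^2,\qquad Y_\bha=r\,\ell\wedge n+a\cos\theta\;e^1\wedge e^2.
\]
In the coordinates $x^0=v-r$, $x^1+ix^2=(r+ia)e^{i\varphi}\sin\theta$, $x^3=r\cos\theta$, they read
\begin{equation}
\label{EqKS}
  g_b=\underline g-\frac{2\bhm r}{\varrho^2}n^2,\qquad Y_\bha=dx^0\wedge(x\cdot dx)+a\,dx^1\wedge dx^2,
\end{equation}
where $x=(x^1,x^2,x^3)$ and $\underline g=(dx^0)^2-dx^2$. These formulas make sense for all $\bhm>0$, $a\geq0$ and $r>0$. Rotating $x$ defines $g_b$ and $Y_\bha$ for all $\bha\in\R^3$, with smooth dependence on $b$. Other smooth presentations of the Kerr family change $\dot g_b(\dot b)$ by a pure gauge term.

We now fix $b$. The function $t$ differs from $v$ by a function of $r$, so $\pa_t=\pa_v=\pa_{x^0}$. Tensors and operators invariant under $\pa_t$ are called \emph{stationary}. The Killing fields of $g$ are spanned by $\pa_t$ and $\pa_\varphi$ if $a\neq0$, and by $\pa_t$ and the rotations if $a=0$. A Killing field on a connected open subset of $M$ is the restriction of one of these.

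\subsection{The Teukolsky equation}

Let $\dot\Psi_0,\dot\Psi_4$ be the extreme components of the linearized Weyl tensor of $h$ in the Kinnersley tetrad. We set
\begin{equation}
\label{EqScalars}
  \psi_2[h]=r^{-4}\Delta^2\dot\Psi_0,\qquad\psi_{-2}[h]=\zeta^4\Delta^{-2}\dot\Psi_4.
\end{equation}
These are smooth functions on $M$ of spin weight $s=\pm2$. They vanish for $h=\cL_Vg$ and for $h=\dot g_b(\dot b)$. If $h$ solves \eqref{EqEin}, then $\cT_s(r^{2+s}\psi_s[h])=0$ by \cite{Teu73}. In ingoing coordinates, see \cite[\S3]{Mil23},
\begin{equation}
\label{EqTeuk}
\begin{split}
  \cT_s&=-\Delta\pa_r^2-(1-s)\Delta'\pa_r-2\bigl((r^2+a^2)\pa_v+a\pa_\varphi\bigr)\pa_r-2(1-2s)r\pa_v+Q,\\
  Q&=\Lambda-s^2+s-a^2\sin^2\theta\,\pa_v^2-2a\,\pa_v\pa_\varphi+2ias\cos\theta\,\pa_v.
\end{split}
\end{equation}
Here $\Lambda=\slashed\nabla^*\slashed\nabla+s^2$ has the eigenvalues $l(l+1)$, $l\geq2$. We write $S_m$, $|m|\leq2$, for the usual basis of the $l=2$ eigenspace, with $\pa_\varphi S_m=imS_m$.

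Unless stated otherwise, we now use the coordinates $(t,r,\omega)$. Let $\cA^p$ be the space of smooth sections on $X$ which are $O(r^{-p})$ together with all derivatives along $r\pa_r$ and $\slashed\nabla$. Then $\cX^p=\cA^p\times\cA^{p+1}$ is a Fr\'echet space with the seminorms $\|\cdot\|_{p,N}$ of \eqref{EqDataNorm}. Let $\cD^k$ be the space of operators of order at most $k$ in $r\pa_t$, $r\pa_r$, $\slashed\nabla$ with coefficients in $\cA^0$.

Fix $s=\pm2$ and put $P=r^{-4-s}\cT_sr^{2+s}$, so that $P\psi_s[h]=0$. Since $dv=dt+\frac{r^2+a^2}{\Delta}dr$ for large $r$, formula \eqref{EqTeuk} gives
\begin{equation}
\label{EqFlatOp}
  P-\underline P\in r^{-3}\cD^2,\qquad r^2\underline P:=r^2\pa_t^2+2sr\pa_t-(r\pa_r+2)(r\pa_r+3)+\Lambda.
\end{equation}
We also write
\begin{equation}
\label{EqA}
  r^2P=A_2\,r^2\pa_t^2+A_1\,r\pa_t+A_0,
\end{equation}
where $A_j\in\cD^{2-j}$ contains no time derivatives. As $dt$ is timelike, $A_2^{-1}\in\cA^0$.

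The boundary $r=r_0$ is spacelike. So for smooth $f=(f_0,f_1)$ there is a unique smooth solution $\psi=Uf$ on $M$ of
\[
  P\psi=0,\qquad(\psi,\pa_t\psi)|_{t=0}=f.
\]
The speed of propagation in $r$ is bounded. The following is \cite[Theorems~1.1 and~1.2, Corollaries~8.3 and~8.5]{Mil23}, restricted to bounded $r$. The unknown there is $r^{2+s}\psi$.

\begin{thm}[Millet]
\label{ThmMillet}
Let $s=\pm2$. There is $\eps_0>0$ such that the following holds as $t\to\infty$, uniformly for bounded $r$.
\begin{enumerate}
\item If $f\in\cX^p$ with $3+s<p<4+s$, then $\pa_t^jUf=O(t^{-p-j+\eps})$ for all $j\in\N_0$ and $\eps>0$.
\item If $f$ is smooth with compact support, then $Uf=t^{-7}Lf+O(t^{-7-\eps_0})$, where $Lf$ is stationary. The map $L$ is not identically zero.
\end{enumerate}
\end{thm}

The fact that $L\neq0$ is used only for the case $\beta>5$ of Theorem~\ref{ThmSharp}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
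\section{Recovery of the metric from the Teukolsky scalars}
\label{SR}

\subsection{An approximately flat metric}

Consider Lorentzian metrics $\sfg$ on an open subset of $M$ whose 2-jet is close to that of $g$. A tensor $A(\sfg)$ is \emph{natural} if it depends smoothly on a finite jet of $\sfg$ and commutes with pullback by local diffeomorphisms near the identity. Its linearization $\dot A[h]=\frac{d}{d\eps}A(g+\eps h)|_{\eps=0}$ is a stationary differential operator in $h$, and
\begin{equation}
\label{EqNat}
  \dot A[\cL_Vg]=\cL_V\bigl(A(g)\bigr).
\end{equation}
Let $\cE$ be a list of natural tensors which vanish at $g$. We write $A\sim B$ modulo $\cE$ if $A-B$ is a finite sum of contractions of natural tensors with the $\nabla^j\cE$, $j\geq0$. This relation is preserved by covariant differentiation. It implies that $\dot A-\dot B$ is a stationary differential operator, with coefficients smooth on all of $M$, applied to $\dot\cE$.

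We use 2-spinors with the conventions of \cite{PR}. On Kerr, the map $\phi_{AB}\mapsto\Psi_{AB}{}^{CD}\phi_{CD}$ defined by the Weyl spinor has the simple eigenvalue $-2\Psi_2=2\bhm\zeta^{-3}$. The eigenvector is $o_{(A}\iota_{B)}$, where the normalized dyad $o,\iota$ corresponds to $\ell,n$. For nearby $\sfg$ the simple eigenvalue persists, and its eigenvector again has the form $o_{(A}\iota_{B)}$ for a nearby normalized dyad. In this dyad $\Psi_1=\Psi_3=0$, and the eigenvalue is $-2\Psi_2$. We define natural tensors by
\begin{gather*}
  \cW_{ABCD}=\Psi_{ABCD}-6\Psi_2\,o_{(A}o_B\iota_C\iota_{D)},\qquad\zeta=(-\bhm/\Psi_2)^{1/3},\qquad\kappa_{AB}=\zeta\,o_{(A}\iota_{B)},\\
  \xi_{AA'}=\tfrac23\nabla^B{}_{A'}\kappa_{AB},\qquad T=\Re\xi,\qquad Y=\kappa_{AB}\bar\eps_{A'B'}+\text{c.c.}
\end{gather*}
Here $\bhm$ is the fixed mass of $g$, and the cube root is the one near $r-ia\cos\theta$. At $\sfg=g$ we have $\cW=0$, $Y=Y_\bha$ and $\xi=\pa_t$; see \cite[\S II]{AAB19}. The only nonzero components of $\dot\cW[h]$ are nowhere vanishing stationary multiples of $\psi_{\pm2}[h]$.

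\begin{lemma}
\label{LemmaWP}
We have $\cL_\xi\sfg\sim0$ modulo $(\Ric,\cW)$. Modulo $(\Ric,\cW,\Im\xi)$, we have
\begin{equation}
\label{EqClosed}
\begin{split}
  \nabla_\mu Y_{\nu\rho}&\sim\sfg_{\mu\nu}T_\rho-\sfg_{\mu\rho}T_\nu,\\
  \nabla T&\sim-\bhm\zeta^{-3}\kappa_{AB}\bar\eps_{A'B'}+\text{\upshape c.c.},\\
  \Riem(\sfg)&\sim-6\bhm\zeta^{-5}\kappa_{(AB}\kappa_{CD)}\bar\eps_{A'B'}\bar\eps_{C'D'}+\text{\upshape c.c.}
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
We first work modulo $(\Ric,\cW)$. The Bianchi identity gives
\[
  \nabla^{AA'}\bigl(\Psi_2\,o_{(A}o_B\iota_C\iota_{D)}\bigr)\sim0.
\]
In Newman--Penrose notation, the eight components of the left hand side are nonzero multiples of the spin coefficients $\kappa,\sigma,\nu,\lambda$ and of
\[
  D\zeta+\rho\zeta,\quad\delta\zeta+\tau\zeta,\quad D'\zeta-\mu\zeta,\quad\bar\delta\zeta-\pi\zeta.
\]
The same is true of the eight components of $\nabla_{A'(A}\kappa_{BC)}$; see \cite{WP70}. Hence
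\begin{equation}
\label{EqKilSp}
  \nabla_{AA'}\kappa_{BC}\sim-\eps_{A(B}\xi_{C)A'}.
\end{equation}
Differentiate this and antisymmetrize in the two derivatives. By the Ricci identity, this expresses every irreducible part of $\nabla\xi$, except the one of the form $\phi_{A'B'}\eps_{AB}$, through the curvature and $\kappa$. The result, as in \cite[\S6.7]{PR} or \cite[\S II]{AAB19}, is
\begin{equation}
\label{EqKilVec}
  \nabla_{AA'}\xi_{BB'}\sim-\tfrac12\Psi_{ABCD}\kappa^{CD}\bar\eps_{A'B'}+\phi_{A'B'}\eps_{AB}=\Psi_2\kappa_{AB}\bar\eps_{A'B'}+\phi_{A'B'}\eps_{AB}
\end{equation}
with $\phi$ symmetric. The right hand side is a 2-form, so $\cL_\xi\sfg\sim0$.

Now work also modulo $\Im\xi$. The first relation in \eqref{EqClosed} is the tensor form of \eqref{EqKilSp}. The second follows from \eqref{EqKilVec} because $\nabla T$ is real. The third is the definition of $\cW$.
\end{proof}

Next comes some linear algebra at a point. Let $\sfg$ be a Lorentzian inner product, $Y$ a 2-form and $T$ a vector. Suppose that in some null coframe
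\begin{equation}
\label{EqNormalForm}
  \sfg=2\ell n-(e^1)^2-(e^2)^2,\qquad Y=\mathsf r\,\ell\wedge n+\mathsf y\,e^1\wedge e^2,\qquad\mathsf r>0,\qquad n(T)=1.
\end{equation}
The endomorphism associated with $Y$ then has the eigenvalues $\pm\mathsf r$, $\pm i\mathsf y$, and $\ell,n$ belong to the simple eigenvalues $\pm\mathsf r$. So the condition is open, and
\[
  n\qquad\text{and}\qquad H:=\frac{2\bhm\,\mathsf r}{\mathsf r^2+\mathsf y^2}
\]
are smooth functions of $(\sfg,Y,T)$. For the natural tensors above, $\zeta=\mathsf r-i\mathsf y$. We define
\[
  \eta:=\sfg+Hn^2,\qquad G(\sfg,Y,T):=\sfg-Hn^2.
\]
Passing from $\sfg$ to $\eta$ replaces $\ell$ by $\ell+\frac12Hn$ in \eqref{EqNormalForm}, and leaves $n$ and $H$ unchanged. Therefore
\begin{equation}
\label{EqInvert}
  \sfg=G(\eta,Y,T).
\end{equation}
By \eqref{EqKS} we have $\eta(g)=\underline g$, and for $\lambda>0$,
\begin{equation}
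\label{EqFamily}
  G(\underline g,\lambda Y_{\bha'},\lambda\pa_{x^0})=g_{(\lambda^{-3}\bhm,\,\bha')}.
\end{equation}

\begin{prop}
\label{PropFlat}
Let $\nabla^\eta$ be the Levi-Civita connection of $\eta$. Modulo $(\Ric,\cW,\Im\xi)$,
\[
  \Riem(\eta)\sim0,\qquad\nabla^\eta T\sim0,\qquad\nabla^\eta_\mu Y_{\nu\rho}-(\eta_{\mu\nu}\eta_{\rho\sigma}-\eta_{\mu\rho}\eta_{\nu\sigma})T^\sigma\sim0.
\]
\end{prop}
\begin{proof}
Use oriented and time-oriented $\sfg$-orthonormal frames. Let $\mathcal U$ be the open set of pairs $(Y,T)$ which satisfy \eqref{EqNormalForm} with $n$ future directed, and for which $\sfg(T,T)+H>0$. On Kerr $\sfg(T,T)+H=1$, so our tensors take values in $\mathcal U$.

The tensor $Hn^2$ and the right hand sides of \eqref{EqClosed} are smooth Lorentz-equivariant functions on $\mathcal U$. Each of the three tensors in the statement is an algebraic expression in $Y$, $T$, $\nabla Y$, $\nabla T$, $\Riem(\sfg)$ and $\nabla^j(Hn^2)$, $j\leq2$. Apply the chain rule, and substitute \eqref{EqClosed} after each differentiation. This shows that each tensor is $\sim F(Y,T)$ for a smooth equivariant function $F$ on $\mathcal U$. Moreover, it equals $F(Y,T)$ for any triple $(\sfg,Y,T)$ which satisfies \eqref{EqClosed} with equality. It remains to show that $F=0$.

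For all $\lambda>0$ and $\bha'\in\R^3$, the triple
\begin{equation}
\label{EqTriples}
  \bigl(g_{(\lambda^{-3}\bhm,\,\bha')},\ \lambda Y_{\bha'},\ \lambda\pa_{x^0}\bigr)
\end{equation}
satisfies \eqref{EqClosed} with equality in $r>0$. For it $\eta=\underline g$, and the three tensors vanish by \eqref{EqKS}. So $F$ vanishes at every value taken by such a triple.

By \eqref{EqNormalForm}, a point of $\mathcal U$ is determined up to a Lorentz transformation by $\zeta$, $\sfg(T,T)$ and $T_\perp:=(e^1(T)^2+e^2(T)^2)^{1/2}$. For \eqref{EqTriples}, with $a'=|\bha'|$,
\[
  \sfg(T,T)+H=\lambda^2,\qquad\zeta=\lambda(r-ia'\cos\theta),\qquad|\zeta|\,T_\perp=\lambda^2a'\sin\theta.
\]
Given any point of $\mathcal U$, these equations can be solved for $\lambda>0$, $r>0$, $a'\geq0$ and $\theta\in[0,\pi]$. Hence $F=0$.
\end{proof}

\subsection{Integration modulo the Teukolsky scalars}

For the rest of this section, $h$ solves \eqref{EqEin} on $M$, and all objects that we construct depend linearly on $h$. We write $u\equiv0$ if for all $k$ and $R_0\geq4\bhm$ there are $k',C$, independent of $h$ and $\tau$, such that
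\[
  \|u\|_{k,R_0,\tau}\leq C\sum_{s=\pm2}\|\psi_s[h]\|_{k',R_0,\tau}.
\]
Stationary differential operators preserve this relation. Functions of $t$ are regarded as functions on $M$. Tensor indices now refer to the coordinates $x^\mu$ and are lowered with $\underline g$. Latin indices run from $1$ to $3$, and repeated indices are summed.

For a symmetric 2-tensor $q$, define the 1-forms
\[
  \varpi_{\nu\rho}(q)=(\pa_\nu q_{\rho\mu}-\pa_\rho q_{\nu\mu})\,dx^\mu.
\]
Up to a constant factor, $d\varpi_{\nu\rho}(q)$ is the linearization at $\underline g$ of the Riemann tensor in the direction $q$.

\begin{lemma}
\label{LemmaInt}
\leavevmode
\begin{enumerate}
\item If $u$ is a function with $du\equiv0$, then $u\equiv c(t)$ with $c'\equiv0$.
\item If $\alpha$ is a 1-form with $d\alpha\equiv0$, then $\alpha\equiv du$ for some function $u$.
\item If $d\varpi_{\nu\rho}(q)\equiv0$ for all $\nu,\rho$, then $q\equiv\cL_V\underline g$ for some vector field $V$.
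\item Let $Z_i$ be a basis of the Killing fields of $g$. If $\cL_Kg\equiv0$, then $K\equiv\sum c_i(t)Z_i$ with $c_i'\equiv0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $x_*\in X$ with $r=4\bhm$. Let $d_X$ be the differential along the level sets of $t$. Integration along paths in $\{r\leq R_0\}$ commutes with $\pa_t$, so $d_Xu\equiv0$ implies $u\equiv u(t,x_*)$. This gives (1).

For (2), let $\alpha_X$ be the pullback of $\alpha$ to the level sets of $t$. On the sphere $r=r_0$, let $u_1$ be the potential, with mean zero, of the exact part in the Hodge decomposition of $\alpha_X$. Extend it by $\pa_ru_1=\alpha(\pa_r)$. The form $\alpha_X-d_Xu_1$ has no $dr$ component, and its $r$-derivative is $\iota_{\pa_r}d_X\alpha_X$. At $r=r_0$ it is coexact, since $H^1(\Sph^2)=0$, and is therefore bounded in terms of $d_X\alpha_X$ by elliptic estimates. So $\alpha-du_1\equiv w\,dt$ for a function $w$. Then $d_Xw\equiv0$, and we take $u=u_1+\int_0^tw(t',x_*)\,dt'$.

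For (3), part (2) gives $\varpi_{\nu\rho}(q)\equiv df_{\nu\rho}$ with $f_{\nu\rho}=-f_{\rho\nu}$. Substituting this relation shows that $d\bigl((q_{\mu\rho}+f_{\mu\rho})dx^\mu\bigr)\equiv0$. By (2) again, $q_{\mu\rho}+f_{\mu\rho}\equiv2\pa_\mu V_\rho$. Now symmetrize.

For (4), let $\mathsf D$ be the Killing transport connection of $g$ on $TM\oplus\Lambda^2T^*M$, and put $jK=(K,dK^\flat)$. Then $\mathsf D\,jK$ is a stationary first order operator applied to $\cL_Kg$, and the parallel sections are the $jZ$ with $Z$ Killing. Differentiating $\mathsf D\,jK\equiv0$ shows that the curvature of $\mathsf D$, and each of its covariant derivatives, maps $jK$ to a tensor $\equiv0$.

The connection is analytic in ingoing coordinates, and $M$ is simply connected. So at each point the common kernel of these maps is the span of the $jZ_i$; see \cite[Ch.~II, \S10]{KN}. At $(t,x_*)$, finitely many of the maps already have this kernel, and they are independent of $t$. Thus there are functions $c_i(t)$ such that $\sigma:=jK-\sum c_i(t)jZ_i$ satisfies $\sigma(t,x_*)\equiv0$. The spatial components of $\mathsf D\sigma$ are those of $\mathsf D\,jK$, and $\mathsf D$ commutes with $\pa_t$. Gr\"onwall's inequality along spatial paths therefore gives $\sigma\equiv0$. Finally, $\sum c_i'\,jZ_i=\mathsf D_{\pa_t}(jK-\sigma)\equiv0$.
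\end{proof}

\subsection{The NUT and acceleration parameters}

\begin{prop}
\label{PropK}
The vector field $K[h]:=\Im\dot\xi[h]$ satisfies $K[h]\equiv0$.
\end{prop}
\begin{proof}
Take the imaginary part of $\cL_\xi\sfg\sim0$ and linearize. This shows that $\cL_Kg$ is a stationary differential operator applied to $\dot\cW$. By Lemma~\ref{LemmaInt}(4),
\[
  K\equiv\sum c_i(t)Z_i,\qquad c_i'\equiv0.
\]

\pfstep{An integral which detects the $c_i$.} For a symmetric 2-tensor $q$, consider the $\R^4$-valued 1-form
\[
  \Theta(q)=\Bigl(q_{\mu0}\,dx^\mu-x^i\varpi_{i0}(q),\ \bigl(\varpi_{ij}(q)\bigr)_{i<j}\Bigr).
\]
Its first component has differential $-x^i\,d\varpi_{i0}(q)$. So $d\Theta(q)$ is a stationary linear expression in the linearized curvature of $q$. For a vector field $V$, put $f_{\nu\rho}=\pa_\nu V_\rho-\pa_\rho V_\nu$. Then $\varpi_{\nu\rho}(\cL_V\underline g)=df_{\nu\rho}$, and hence
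\begin{equation}
\label{EqJ}
  \Theta(\cL_V\underline g)=dJ(V),\qquad J(V):=\bigl(2V_0-x^if_{i0},\ (f_{ij})_{i<j}\bigr).
\end{equation}
The vectors $J(\pa_t)$ and $J(\pa_\varphi)$ are constant and linearly independent.

By Proposition~\ref{PropFlat}, there are stationary differential operators $B_1,B_2$ on $M$ such that every solution of \eqref{EqEin}, on any open subset of $M$, satisfies
\begin{equation}
\label{EqB}
  d\Theta(\dot\eta[h])=B_1\dot\cW[h]+B_2K[h].
\end{equation}
Let $\cS_\tau=\{t=\tau,\ r=4\bhm\}$. For a Killing field $Z$, put $I(Z)=\int_{\cS_\tau}B_2Z\in\R^4$; this does not depend on $\tau$. Integrating \eqref{EqB} over $\cS_\tau$ and using Stokes' theorem gives $\sum c_i(t)I(Z_i)\equiv0$. It thus suffices to prove that $I$ is injective.

We do this on the span of $\pa_t$ and $\pa_\varphi$. This is enough also for $a=0$, since each Killing field then lies in this span for a suitable choice of polar axis.

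\pfstep{Evaluation on singular solutions.} In Boyer--Lindquist coordinates $(\hat t,r,\theta,\phi)$, for $r$ near $4\bhm$ and $0<\theta<\pi$, consider the metrics
\begin{align*}
  \frac{1}{(1-\alpha r\cos\theta)^2}\Bigl\{&\frac{\mathcal Q}{\Sigma}\bigl[d\hat t-(a\sin^2\theta+4l\sin^2\tfrac\theta2)\,d\phi\bigr]^2-\frac{\Sigma}{\mathcal Q}dr^2-\frac{\Sigma}{\mathcal P}d\theta^2\\
  &-\frac{\mathcal P\sin^2\theta}{\Sigma}\bigl[a\,d\hat t-(r^2+(a+l)^2)\,d\phi\bigr]^2\Bigr\},
\end{align*}
where
\[
  \Sigma=r^2+(l+a\cos\theta)^2,\quad\mathcal P=1-2\alpha\bhm\cos\theta+\alpha^2a^2\cos^2\theta,\quad\mathcal Q=(\Delta-l^2)(1-\alpha^2r^2).
\]
For $\alpha=0$ this is the Kerr--NUT family, and for $l=0$ it is the accelerating Kerr family. Both are Ricci-flat and of type D \cite[\S\S4.2--4.3]{GP06}, and both pass through $g$.

Let $h^\sharp$ be the derivative of either family at $g$. Then $\dot\cW[h^\sharp]=0$, so $K^\sharp:=K[h^\sharp]$ is a Killing field. It commutes with $\pa_\varphi$, and hence lies in the span of $\pa_t,\pa_\varphi$. Away from the axis, \eqref{EqB} gives $d\Theta(\dot\eta[h^\sharp])=B_2K^\sharp$.

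The Kerr--NUT family is smooth at $\theta=0$, and it becomes smooth at $\theta=\pi$ when written in terms of $\hat t-4l\phi$. The accelerating family becomes smooth at $\cos\theta=\pm1$ when $(1\mp2\alpha\bhm+\alpha^2a^2)\phi$ is used as the $2\pi$-periodic angle. Differentiating in the parameter, we find that near $\cos\theta=\pm1$,
\[
  h^\sharp=h_\pm+\cL_{\phi Z_\pm}g,
\]
with $h_\pm$ smooth across the axis. In the two cases,
\[
  (Z_+,Z_-)=(0,\,-4\pa_t),\qquad\text{respectively}\qquad(Z_+,Z_-)=(-2\bhm\,\pa_\varphi,\,2\bhm\,\pa_\varphi).
\]
By \eqref{EqNat} and \eqref{EqJ}, $\Theta(\dot\eta[h^\sharp])$ is locally the sum of a smooth form and $dJ(\phi Z_\pm)$. The function $J(\phi Z_\pm)$ increases by $2\pi J(Z_\pm)$ around the axis. Apply Stokes' theorem on $\cS_\tau$ with two polar caps removed, and shrink the caps. Up to the choice of orientation, this gives
\[
  I(K^\sharp)=2\pi J(Z_--Z_+).
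\]
So the image under $I$ of the span of $\pa_t,\pa_\varphi$ contains $J(\pa_t)$ and $J(\pa_\varphi)$. Hence $I$ is injective on this span.
\end{proof}

\subsection{Construction of the gauge}

\begin{proof}[Proof of Theorem~\ref{ThmRec}]
By Proposition~\ref{PropK}, the linearizations of the three tensors in Proposition~\ref{PropFlat} are $\equiv0$. By Lemma~\ref{LemmaInt}(3), $\dot\eta\equiv\cL_V\underline g$ for some $V$. We subtract $\cL_Vg$ from $h$, which does not change $\psi_{\pm2}$. By \eqref{EqNat} we then have $\dot\eta\equiv0$. With $c:=\dot T$, the other two relations become
\[
  dc_\mu\equiv0,\qquad\pa_\mu\dot Y_{\nu\rho}\equiv\underline g_{\mu\nu}c_\rho-\underline g_{\mu\rho}c_\nu.
\]
Put $\Omega=\dot Y-c_\mu dx^\mu\wedge(x\cdot dx)$. Then
\[
  d\Omega_{ij}\equiv0,\qquad d\Omega_{0i}\equiv c_i\,dx^0.
\]

\pfstep{Removal of the motion of the black hole.} The spatial components $Y_{ij}$ of $Y_\bha$ are constant. Define
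\[
  w^i=\Omega_{0i}-c_jY_{ji},\qquad W=w^i\pa_{x^i}+(c_ix^i)\pa_{x^0}.
\]
Then $dw^i\equiv c_i\,dx^0$. Using this, $dc_\mu\equiv0$, and $\cL_WY_\bha=d\,\iota_WY_\bha$, we compute
\begin{gather*}
  \cL_W\underline g\equiv0,\qquad\cL_W\pa_{x^0}\equiv c^i\pa_{x^i},\\
  \cL_WY_\bha\equiv c_jdx^j\wedge(x\cdot dx)+(w^i+c_jY_{ji})\,dx^0\wedge dx^i.
\end{gather*}
After subtracting $\cL_Wg$ from $h$, we therefore have
\[
  \dot\eta\equiv0,\qquad\dot T\equiv c_0\,\pa_{x^0},\qquad\dot Y\equiv c_0\,dx^0\wedge(x\cdot dx)+\tfrac12\Omega_{ij}\,dx^i\wedge dx^j.
\]
By Lemma~\ref{LemmaInt}(1), we may replace $c_0$ and $\Omega_{ij}$ by functions of $t$ whose derivatives are $\equiv0$. For each $t$, the right hand sides are then a derivative of $(\underline g,\lambda\pa_{x^0},\lambda Y_{\bha'})$ with respect to $(\lambda,\bha')$ at $(1,\bha)$. The identities \eqref{EqInvert} and \eqref{EqFamily} are pointwise, so their linearizations give
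\begin{equation}
\label{EqModul}
  h\equiv\dot g_b\bigl(\dot b(t)\bigr),\qquad\dot b(t)=(\dot\bhm(t),\dot\bha(t)),\qquad\tfrac{d}{dt}\dot b(t)\equiv0.
\end{equation}

\pfstep{Freezing the parameters.} For each Killing field $Z$ of $g$, the Abbott--Deser charge $\mathcal C_Z[h]$ is the integral over $\cS_\tau$ of a stationary first order operator applied to $h$; see \cite{AD82,IW94}. For solutions of \eqref{EqEin} it is independent of $\tau$. Up to nonzero constant factors, its value on $\dot g_b(\dot\bhm,\dot\bha)$ is $\dot\bhm$ if $Z=\pa_t$, and $\mathbf e\cdot(\dot\bhm\bha+\bhm\dot\bha)$ if $Z$ is the rotation about $\mathbf e$.

Apply these charges to \eqref{EqModul}. It follows that $\dot\bhm(t)$ is $\equiv$ a constant. The same holds for $\dot\bha(t)$ if $\bha=0$, and for the component of $\dot\bha(t)$ along $\bha$ if $\bha\neq0$. In the latter case, let $\mathbf e\perp\bha$. Then $\dot g_b(0,\mathbf e)=\cL_Og$ for a rotation vector field $O$. Since $u(t)\cL_Og\equiv\cL_{u(t)O}\,g$ whenever $u'\equiv0$, the remaining components of $\dot\bha(t)$ can be absorbed into the gauge term.

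Thus the original $h$ satisfies $h\equiv\dot g_b(\dot b)+\cL_Vg$ for a constant $\dot b$ and some $V$. This is the theorem.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Decay estimates for the Teukolsky equation}
\label{SD}

\begin{thm}
\label{ThmTeuk}
Let $s=\pm2$, $p\geq0$, $k\in\N_0$ and $R_0\geq4\bhm$. There are $N$ and $C$ such that, for all smooth $f$,
\[
  \|Uf\|_{k,R_0,t}\leq C\la t\ra^{-\min(p,7)}\|f\|_{p,N}.
\]
\end{thm}

We fix $s$ and $R_0$, and abbreviate $\|\cdot\|_t=\|\cdot\|_{0,R_0,t}$. We omit the subscript for stationary sections.

For fixed $t$, the quantity $\|Uf\|_{k,R_0,t}$ is a continuous seminorm on $\cX^p$. By the uniform boundedness principle, a decay rate which holds for each $f\in\cX^p$ therefore holds with a constant $C\|f\|_{p,N}$. By cutting off $f$ and using finite speed of propagation, the estimate then extends to all smooth $f$.

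\subsection{Integration in time}

\begin{lemma}
\label{LemmaTimeInt}
Let $p\notin\Z$ and $f\in\cX^p$. Then $Uf=\pa_tUf'+Uf''$ with $f'\in\cX^{p-1}$ and $f''$ smooth and compactly supported.
\end{lemma}
\begin{proof}
By \eqref{EqA}, we can take $f'=(u,f_0)$ if $u\in\cA^{p-1}$ solves
\[
  A_0u=-r^2A_2f_1-A_1(rf_0)\in\cA^{p-1}
\]
for large $r$. The operator $\underline A_0=\Lambda-(r\pa_r+2)(r\pa_r+3)$ is elliptic and translation-invariant on the cylinder $\R_{\log r}\times\Sph^2$. Its indicial roots $l-2$ and $-l-3$ are integers. It is therefore an isomorphism $r^{1-p}\mathcal C^{2,1/2}\to r^{1-p}\mathcal C^{0,1/2}$ of weighted H\"older spaces on the cylinder \cite{MP78}.

By \eqref{EqFlatOp}, the coefficients of $A_0-\underline A_0$ lie in $\cA^1$. Cut off to a sufficiently distant region, this difference has small operator norm. A Neumann series then produces $u$, and Schauder estimates give $u\in\cA^{p-1}$.
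\end{proof}

Fix $\eps_1>0$ such that $q:=7+2\eps_1<\min(7+\eps_0,\frac{36}{5})$.

\begin{lemma}
\label{LemmaFast}
Let $q<p<8$. The map $L$ extends to $\cX^p$, and there are $C,N$ such that
\[
  \|Lf\|+t^q\|Uf-t^{-7}Lf\|_t\leq C\|f\|_{p,N},\qquad t>0,\quad f\in\cX^p.
\]
\end{lemma}
\begin{proof}
Let $j=4-s$, so that $3+s<p-j<4+s$. Time derivatives of solutions with compactly supported data again have compactly supported data. So $j$ applications of Lemma~\ref{LemmaTimeInt} give $Uf=\pa_t^jUf'+Uf''$, with $f'\in\cX^{p-j}$ and $f''$ compactly supported. By Theorem~\ref{ThmMillet}, $Uf=t^{-7}Lf''+O(t^{-q})$. The limit $Lf:=\lim_{t\to\infty}t^7Uf$ is continuous in $f$ by the Banach--Steinhaus theorem, and uniform boundedness gives the estimate.
\end{proof}

\subsection{Data supported at a single scale}

Let $\cY$ be the space of smooth pairs $f$ on $(0,\infty)\times\Sph^2$ supported in $\frac12\leq r\leq2$. For $R\geq4R_0$, put
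\[
  f_R=\bigl(f_0(r/R,\omega),\ R^{-1}f_1(r/R,\omega)\bigr).
\]
All estimates for $f_R$ are uniform in $R$ and for $f$ in bounded subsets of $\cY$. By finite speed of propagation, there is $c>0$ such that
\begin{equation}
\label{EqSpeed}
  \|Uf_R\|_t=0\qquad\text{for }t\leq cR.
\end{equation}
We have $\|f_R\|_{p,N}\lesssim R^p$. So Lemma~\ref{LemmaFast}, with $p=q+\eps$ and with $p=\frac{36}{5}$, gives
\begin{align}
\label{EqLossy1}
  \|Uf_R-t^{-7}Lf_R\|_t&\lesssim R^\eps(R/t)^q\qquad\text{for every }\eps>0,\\
\label{EqLossy2}
  \|Uf_R\|_t&\lesssim R^{1/5}(R/t)^7.
\end{align}

A dyadic partition of unity splits any $f\in\cX^p$ as
\begin{equation}
\label{EqDyadic}
  f=f^{(0)}+\sum_{R\in4R_0\cdot2^{\N_0}}R^{-p}\bigl(f^{(R)}\bigr)_R,
\end{equation}
with $f^{(0)}$ compactly supported and the $f^{(R)}$ bounded in $\cY$. Take $p=\frac54$ and sum \eqref{EqLossy2} over $R\leq t/c$. We obtain, for some $N_0$,
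\begin{equation}
\label{EqCrude}
  \|Uf\|_t\lesssim\la t\ra^{-21/20}\|f\|_{5/4,N_0}.
\end{equation}
To remove the positive powers of $R$ from \eqref{EqLossy1}--\eqref{EqLossy2}, we use two kinds of model solutions.

\begin{lemma}
\label{LemmaMink}
For $f\in\cY$ there are smooth solutions $\Phi_m$, $|m|\leq2$, of the scalar wave equation on Minkowski space, with data supported in $\frac12\leq r\leq2$, such that
\[
  \sum_m\Phi_m(t,r\omega)S_m(\omega)
\]
is annihilated by $\underline P$ in $r>0$ and has Cauchy data $f$. The $\Phi_m$ vanish for $t\geq0$ unless $|t-r|\leq2$. Each of their Cartesian derivatives is bounded, uniformly for $f$ in bounded sets.
\end{lemma}
\begin{proof}
Complex conjugation and time reversal exchange $s=2$ and $s=-2$, so let $s=2$. Consider the massless spin 2 equation $\pa^{AA'}\Psi_{ABCD}=0$ on Minkowski space. In a radial dyad, its suitably normalized components $\Psi_j$ have spin weight $2-j$, and the equation reads
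\begin{equation}
\label{EqSpin2}
  (r\pa_t+r\pa_r+4-j)\Psi_{j+1}=\bar\eth\Psi_j,\qquad(r\pa_t-r\pa_r-j-1)\Psi_j=\eth\Psi_{j+1},\qquad0\leq j\leq3.
\end{equation}
On spin weight $2$ we have $\eth\bar\eth=2-\Lambda$. So the two equations with $j=0$ imply $\underline P\Psi_0=0$. Eliminating $\pa_t$ from \eqref{EqSpin2} gives the three constraints
\[
  \eth\Psi_{j+1}=\bar\eth\Psi_{j-1}-(2r\pa_r+6)\Psi_j,\qquad j=1,2,3.
\]

On harmonics with $l\geq2$, the operator $\eth$ is invertible for all the spin weights that occur here. At $t=0$ we can therefore put $\Psi_0=f_0$, solve $\eth\Psi_1=rf_1-(r\pa_r+1)f_0$, and solve the constraints successively for $\Psi_2,\Psi_3,\Psi_4$. The resulting data are smooth and supported in $\frac12\leq r\leq2$.

Since they satisfy the constraints, they evolve to a smooth solution of the spin 2 equation on $\R^{1+3}$, and $\Psi_0$ has Cauchy data $f$. The components of $\Psi_{ABCD}$ in a constant dyad solve the wave equation. Now $\Psi_0=\Psi_{ABCD}o^Ao^Bo^Co^D$, and the five components of $o^Ao^Bo^Co^D$ are nonzero multiples of the $S_m$. This defines the $\Phi_m$. The last two claims follow from Kirchhoff's formula.
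\end{proof}

\begin{lemma}
\label{LemmaStat}
For $|m|\leq2$ there is a stationary solution $E_m\in S_m+\cA^1$ of $PE_m=0$.
\end{lemma}
\begin{proof}
By \eqref{EqTeuk}, $r^{-2-s}u(r)S_m$ is a solution if
\[
  \Delta u''+\bigl((1-s)\Delta'+2iam\bigr)u'-(2+s)u=0.
\]
For $s=-2$, take $u=1$. For $s=2$, the left hand side maps $r^j$ to $(j-4)(j+1)r^j$ plus a polynomial of lower degree. So there is a monic quartic solution.
\end{proof}

With $\Phi_m$ as in Lemma~\ref{LemmaMink}, define
\[
  \psi_R^\app=\sum_m\phi_mE_m,\qquad\phi_m(t,r,\omega)=\Phi_m(t/R,\,r\omega/R).
\]

\begin{prop}
\label{PropScale}
Let $\delta=1/(4N_0+20)$. For $f\in\cY$ we have
\begin{align}
\label{EqApprox}
  \|Uf_R-\psi_R^\app\|_t&\lesssim R^{-1/2},\qquad0\leq t\leq R^{1+\delta},\\
\label{EqScale}
  \|Uf_R\|_t&\lesssim(R/t)^7\bigl((R/t)^{\eps_1}+R^{-\delta\eps_1}\bigr),\qquad t>0.
\end{align}
\end{prop}
\begin{proof}
We have $PE_m=0$ and $\underline PS_m=0$. By scaling, $\underline P\sum\phi_mS_m=0$. Therefore
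\[
  F:=P\psi_R^\app=\sum_m\Bigl([P-\underline P,\phi_m]E_m+[\underline P,\phi_m](E_m-S_m)\Bigr).
\]
By \eqref{EqFlatOp} and Lemma~\ref{LemmaStat}, each term is the product of an element of $\cA^3$ with a derivative of $\phi_m$, of order one or two, along $r\pa_t,r\pa_r,\slashed\nabla$. Since $\Phi_m$ has bounded Cartesian derivatives, such a derivative of order $j\geq1$ is $O\bigl(\frac rR(1+\frac rR)^{j-1}\bigr)$. For $t\leq R^{1+\delta}$, $F$ is supported in $r\leq3R^{1+\delta}$. For these $t$ we obtain
\[
  \|(0,A_2^{-1}F(t))\|_{5/4,N_0}\lesssim\sup_{r\leq3R^{1+\delta}}r^{9/4}\,r^{-3}\,\frac rR\Bigl(1+\frac rR\Bigr)^{N_0+1}\lesssim R^{-3/4+\delta(N_0+5/4)}\lesssim R^{-1/2}.
\]
The rate in \eqref{EqCrude} is integrable. So by Duhamel's formula, $F$ contributes $O(R^{-1/2})$ to the left hand side of \eqref{EqApprox}.

The Cauchy data of $Uf_R-\psi_R^\app$ have the form $R^{-1}f'_R$ with $f'$ bounded in $\cY$, because $E_m-S_m\in\cA^1$. By \eqref{EqSpeed} and \eqref{EqLossy2}, they contribute $O(R^{-4/5})$. This proves \eqref{EqApprox}.

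For bounded $R$, \eqref{EqScale} follows from \eqref{EqLossy2}. So assume $R^\delta\geq3$. The quantity $\|\psi_R^\app\|_t$ is bounded, and it vanishes for $t\geq3R$. For $t\leq R^{1+\delta}$ we have $(R/t)^{7+\eps_1}\geq R^{-8\delta}\geq R^{-1/2}$. Hence \eqref{EqApprox} implies \eqref{EqScale} in this range.

At $t=R^{1+\delta}$, compare \eqref{EqApprox} with \eqref{EqLossy1} for $\eps=\delta\eps_1$. This gives
\[
  \|Lf_R\|\lesssim R^{7+7\delta}\bigl(R^{-1/2}+R^{\delta\eps_1-\delta q}\bigr)\lesssim R^{7-\delta\eps_1}.
\]
For $t\geq R^{1+\delta}$ we have $R^{\delta\eps_1}(R/t)^q\leq(R/t)^{7+\eps_1}$. So \eqref{EqLossy1} gives \eqref{EqScale} in this range too.
\end{proof}

\subsection{Summation and higher derivatives}

\begin{proof}[Proof of Theorem~\ref{ThmTeuk}]
Since $\cX^p\subset\cX^7$ for $p\geq7$, we may assume $p\leq7$. It suffices to prove the decay rate for each $\psi=Uf$ with $f\in\cX^p$.

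\pfstep{The case $k=0$.} By \eqref{EqSpeed}, \eqref{EqDyadic} and \eqref{EqScale}, we have for $t\geq1$
\[
  \|\psi\|_t\lesssim t^{-7}+t^{-p}\sum_{R\leq t/c}(R/t)^{7-p}\bigl((R/t)^{\eps_1}+R^{-\delta\eps_1}\bigr)\lesssim t^{-p}.
\]

\pfstep{Derivatives in $t$ and $\omega$.} The operators $\pa_t$, $\pa_\varphi$ and $Q$ commute with $P$. By \eqref{EqA}, they preserve the class of solutions with data in $\cX^p$. By \eqref{EqTeuk}, $\Lambda\psi$ is a linear combination of solutions in this class, with coefficients smooth on $\Sph^2$. Suppose that all solutions in the class are $O(t^{-p})$ in $H^j(\Sph^2)$, uniformly for $r\leq R_0$. Then by ellipticity of $\Lambda$ the same holds in $H^{j+2}(\Sph^2)$. By induction, all derivatives of $\psi$ in $(t,\omega)$ are $O(t^{-p})$.

\pfstep{Radial derivatives.} Use ingoing coordinates, and let $u=r^{2+s}\psi$. Fix $v_0\geq1$ with $\{v\geq v_0,\ r_0\leq r\leq R_0\}\subset M$. For $v_1\geq v_0+1$, let $\mathcal N_{k,j}$ be the supremum of $v^p|\pa_r^iu|_j$ over $i\leq k$, $v_0\leq v\leq v_1$ and $r\leq R_0$. Here $|\cdot|_j$ includes all derivatives in $(v,\omega)$ up to order $j$. The constants below are independent of $v_1$. We have just shown that $\mathcal N_{0,j}\lesssim1$ for all $j$.

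Differentiating \eqref{EqTeuk} $k-1$ times in $r$ gives
\[
  \bigl(\mathsf Z+(k-s)\Delta'\bigr)\pa_r^ku=\sum_{i<k}B_{ki}\,\pa_r^iu,\qquad\mathsf Z=\Delta\pa_r+2(r^2+a^2)\pa_v+2a\pa_\varphi,
\]
where the $B_{ki}$ are stationary operators of order at most two in $(v,\omega)$. Along the backward flow of $\mathsf Z$, $r$ tends monotonically to $r_+$, where $\Delta'>0$. On $(v,\omega)$ the flow acts by translations and rotations. For $k\geq3$, the propagator of this transport equation therefore decays exponentially in $v$, and
\[
  \mathcal N_{k,j}\lesssim1+\mathcal N_{k-1,j+2}.
\]
We also have the interpolation inequality
\[
  \mathcal N_{k-1,j+2}\lesssim\mathcal N_{k,j}^{1-1/k}\,\mathcal N_{0,j+2k+1}^{1/k}.
\]
To prove it, work on unit intervals in $v$, extend in $v$, and make a Littlewood--Paley decomposition in $(v,\omega)$. Apply the Landau--Kolmogorov inequality in $r$ to the piece at frequency $2^i$. This bounds its contribution by $2^{-i/k}$ times the right hand side, and we can sum over $i$.

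Since $\mathcal N_{k,j}$ is finite, the two inequalities give $\mathcal N_{k,j}\lesssim1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of linear stability}
\label{SPf}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Let $f^s$ be the Cauchy data of $\psi_s[h]$. We claim that for every $N$ there is $N'$ such that
\begin{equation}
\label{EqData}
  \|f^s\|_{\beta+2,N}\lesssim\|(\dot\gamma,\dot k)\|_{\beta,N'}.
\end{equation}
Both sides are unchanged if we add to $h$ a tensor $\cL_Wg$ with $W=0$ on $\Sigma_0$. The equation $(h+\cL_Wg)(\nabla t,\cdot)=0$ for $W$ is noncharacteristic at $\Sigma_0$, so it can be solved in Taylor series there. We may thus assume that the linearized lapse and shift vanish to infinite order at $\Sigma_0$.

The Cartesian components of $g$ differ from those of the Minkowski metric by elements of $\cA^1$. The linearized evolution equations for the two fundamental forms then express $r^j\pa_t^jh|_{t=0}$ through $\dot\gamma$ and $r\dot k$, by operators in $r\pa_r,\slashed\nabla$ with coefficients in $\cA^0$. Finally, the map $h\mapsto\psi_s[h]$ lies in $r^{-2}\cD^2$. This proves \eqref{EqData}.

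Take the decomposition of $h$ from Theorem~\ref{ThmRec}. Then \eqref{EqMain} follows from Theorem~\ref{ThmTeuk} with $p=\beta+2$ and from \eqref{EqData}.
\end{proof}

\subsection{Optimality}

Let $s=2$. We construct solutions of \eqref{EqEin} by the classical method of Hertz potentials \cite{KC79,Wal78}. Given a solution of $P\chi=0$, let $\mathsf W$ be the anti-self-dual Weyl field whose only component in the Kinnersley tetrad is $\Psi_0=r^4\Delta^{-2}\chi$. It is smooth on $M$. Then
\[
  (\cH\chi)_{\mu\nu}:=\Re\,\nabla^\rho\bigl(\nabla_\sigma-4\zeta^{-1}\nabla_\sigma\zeta\bigr)\bigl(\zeta^4\,\mathsf W_{(\mu}{}^\sigma{}_{\nu)\rho}\bigr)
\]
solves \eqref{EqEin}. Here indices are raised with $g$; this covariant form is taken from \cite[\S I]{AAB19}. It shows that $\cH$ is the real part of an operator in $r^2\cD^2$. So if $\chi$ has data in $\cX^{\beta+2}$, then the initial data of $\cH\chi$ have finite norms $\|\cdot\|_{\beta,N}$.

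Moreover, by \cite[Equation~(33)]{KSFKP},
\begin{equation}
\label{EqHertz}
  \psi_2[\cH\chi]=c_*\,\eth^4\bar\chi+\pa_t(B\chi+B'\bar\chi),\qquad c_*\neq0.
\end{equation}
Here $B,B'$ are differential operators in $(t,\omega)$ whose coefficients depend only on $\omega$. The operator $\eth^4$ from spin weight $-2$ to spin weight $2$ is invertible.

\begin{proof}[Proof of Theorem~\ref{ThmSharp}]
Let $p=\min(\beta+2,7)$. In any decomposition \eqref{EqDecomp} we have $\psi_2[h]=\psi_2[\tilde h]$. So $\|\tilde h\|_{0,R_0,t}=o(t^{-p})$ would imply
\begin{equation}
\label{EqContra}
  \tau^p\,\psi_2[h](\tau+\cdot)\to0\qquad\text{as }\tau\to\infty,
\end{equation}
in the sense of distributions on $\{0<t<1,\ r_0<r<R_0\}$. We construct $h$ which violates \eqref{EqContra}.

\pfstep{The case $\beta>5$.} Take a compactly supported $f$ and $R_0$ such that $Lf\neq0$ in $r<R_0$, and let $h=\cH Uf$. By Theorem~\ref{ThmMillet} and \eqref{EqHertz}, the limit in \eqref{EqContra} is $c_*\eth^4\overline{Lf}\neq0$.

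\pfstep{The case $-2\leq\beta\leq5$.} Choose $u\in\mathcal C_c^\infty((\frac12,2))$ with $u^{(5)}(1)\neq0$. On Minkowski space, put
\[
  \phi=\frac{u(t+r)-u(t-r)}{r},\qquad\Psi_{ABCD}=\pa_{A0'}\pa_{B0'}\pa_{C0'}\pa_{D0'}\phi.
\]
This is a smooth solution of the spin 2 equation. One of its components is a nonzero multiple of $(\pa_t+\pa_{x^3})^4\phi$. Since $\phi(t,x)=\frac1{2\pi}\int_{\Sph^2}u'(t+x\cdot\omega)\,d\omega$, this component does not vanish at $(t,x)=(1,0)$. As in the proof of Lemma~\ref{LemmaMink}, we obtain $f\in\cY$ and corresponding functions $\Phi_m$ for which
\[
  E:=\sum_m\Phi_m(1,0)E_m\quad\text{satisfies}\quad\|E\|>0.
\]

Define $\hat f\in\cY$ by $c_*\eth^4\overline{\hat f}=f$, and put $h_R=\cH U\hat f_R$. By \eqref{EqHertz} and \eqref{EqA}, the Cauchy data of $\psi_2[h_R]$ are $f_R+R^{-1}f'_R$, with $f'$ bounded in $\cY$. So $\psi_2[h_R]$ satisfies \eqref{EqSpeed} and \eqref{EqScale}. For large $R$, \eqref{EqApprox} and \eqref{EqLossy2} also give
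\[
  \|\psi_2[h_R]-E\|_t\lesssim R^{-1/2},\qquad R\leq t\leq R+1.
\]

For a large number $\Gamma$, put $R_j=\Gamma^j$ and $h=\sum_{j\geq1}R_j^{-p}h_{R_j}$. The sum is locally finite. Since $\sum R_j^{-p}\hat f_{R_j}\in\cX^p$ and $p=\beta+2$, the data of $h$ have the required decay. Let $R_j\leq t\leq R_j+1$. The terms with index $i>j$ vanish in $r\leq R_0$ by \eqref{EqSpeed}. Using \eqref{EqScale} for $i<j$, we get
\[
  \|R_j^p\psi_2[h]-E\|_t\lesssim R_j^{-1/2}+\sum_{1\leq i<j}\Bigl(\frac{R_i}{R_j}\Bigr)^{7-p}\Bigl(\Bigl(\frac{R_i}{R_j}\Bigr)^{\eps_1}+R_i^{-\delta\eps_1}\Bigr)\lesssim\Gamma^{-\delta\eps_1},
\]
with a constant independent of $j$ and $\Gamma$. For large $\Gamma$ this is at most $\frac12\|E\|$, so \eqref{EqContra} fails along $\tau=R_j$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
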